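# Ax–Schanuel for the $j$-function in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the restriction to characteristic zero from the Ax–Schanuel theorem of Pila and Tsimerman. For the elliptic $j$-function modulo any prime we prove a sharp Ax–Schanuel inequality. It implies that the Tate periods of pairwise non-isogenous elliptic curves over a global function field are algebraically independent. We also prove the inequality with derivatives simultaneously for the complex $j$-function and the Drinfeld $j$-function, including the open case of characteristic $2$. Both results follow from one theorem about formal groups. That theorem also proves, over algebraically closed fields, Kowalski's conjecture that Ax's intersection theorem holds in every characteristic.

## 1. Introduction

### 1.1 Previous results

Pila and Tsimerman [PT] proved that if $z_1,\dots,z_n$ are nonconstant functions and the $j(z_i)$ satisfy no modular relation, then
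$$\operatorname{trdeg}_{\mathbb C}\mathbb C\big(z_i,j(z_i),j'(z_i),j''(z_i):i\le n\big)\ \ge\ 3n+\operatorname{rank}(D_lz_i).$$
In characteristic zero this is sharp. It was extended to Shimura varieties by Mok–Pila–Tsimerman [MPT], to variations of Hodge structures by Bakker–Tsimerman [BT], and to flat principal connections by Blázquez-Sanz–Casale–Freitag–Nagloo [BCFN].

In characteristic $p$, the best results I know are the following.

* Binyamini–Novikov–Saettone [BNS] proved Ax–Schanuel with derivatives for the Drinfeld $j$-function when $p$ is odd, through an analogue of [BCFN]. They leave $p=2$ open.
* For the elliptic $j$-function, Voloch [V] proved that one Tate period is transcendental. Jiang [J] treated algebraic varieties whose whole germ lies in a Serre–Tate subtorus, for products of GSpin Shimura varieties and odd $p$. This is the "logarithmic" special case of Ax–Schanuel.
* Kowalski [K1] proved a version of Ax's intersection theorem [A] for a restricted class of commutative groups, including tori. He conjectured the general case ([K1, Question 1.4], [K2, Main Conjecture]).

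### 1.2 Conventions

Throughout, $k$ is an algebraically closed field. An *HS field* (for Hasse–Schmidt) is a field $L\supset k$ with a $k$-algebra homomorphism
$$\theta:L\to L[[s]]=L[[s_1,\dots,s_d]]$$
such that $\theta a\equiv a \pmod{(s)}$ for all $a$, and $\theta a=a$ only for $a\in k$. There are two basic examples:

* a field of characteristic $0$ with commuting derivations $D_l$ and constant field $k$, with $\theta=\exp(\sum s_lD_l)$;
* $L=\operatorname{Frac}k[[t_1,\dots,t_d]]$ in any characteristic, with $\theta f=f(t+s)$.

For $S\subset L$, let $\operatorname{rk}S$ be the height of the ideal $(\theta a-a:a\in S)$ of $L[[s]]$. It depends only on $k(S)$ and is at least the Jacobian rank of $S$. It is at least $1$ whenever $S\not\subset k$, even if the Jacobian vanishes.

By Hensel's lemma, $\theta$ extends uniquely to separable algebraic extensions, and ranks do not change. The constants remain $k$, because the minimal polynomial of a constant has constant coefficients.

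"Isogenous" always means isogenous over an algebraic closure.

### 1.3 New results

Let $j:\Omega\to k$ be one of the following:

* the classical $j$-function, with $k=\mathbb C$ and $\Omega$ the upper half-plane;
* the Drinfeld $j$-function for $A=\mathbb F[T]$, where $\mathbb F$ is any finite field, $k=\mathbb C_\infty$ and $\Omega=k\setminus\mathbb F((1/T))$.

Define the hyperderivatives of $j$ by $j(z+h)=\sum_\nu j^{[\nu]}(z)h^\nu$.

**Theorem A.** *Let $z_1,\dots,z_n\in k[[t_1,\dots,t_d]]$ be nonconstant, with constant terms in $\Omega$. Suppose that the elliptic curves, or Drinfeld modules, with invariants $j(z_i)$ are pairwise non-isogenous. Then*
$$\operatorname{trdeg}_k k\big(z_i,j(z_i),j^{[1]}(z_i),j^{[2]}(z_i):i\le n\big)\ \ge\ 3n+\operatorname{rk}(z_1,\dots,z_n).$$

Over $\mathbb C$ this is the theorem of [PT] in power series form. For odd $p$ it is the formal version of the theorem of [BNS]. The case $p=2$ is new.

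Now consider the elliptic $j$-function in characteristic $p$. For a field $L$ put
$$\widehat{L^\times}=\varprojlim L^\times/(L^\times)^{p^\nu},$$
a $\mathbb Z_p$-module. If $L$ is separably closed and $E/L$ is an ordinary elliptic curve, then $E[p^\infty]$ is an extension of $\mathbb Q_p/\mathbb Z_p$ by $\mu_{p^\infty}$. Its class $Q(E)\in\widehat{L^\times}$ is defined up to an exponent in $\mathbb Z_p^\times$. It plays the role of $q=e^{2\pi iz}$. Note that $E$ is ordinary whenever $j(E)\notin k$.

**Theorem B.** *Let $L$ be a separably closed HS field of characteristic $p>0$. Let $E_1,\dots,E_n$ be pairwise non-isogenous elliptic curves over $L$ with invariants $j_i\notin k$. Let $x_1,\dots,x_m\in L^\times$ be multiplicatively independent modulo $k^\times$. Let $\lambda$ be the $\mathbb Z_p$-rank of the submodule of $\widehat{L^\times}$ generated by the $Q(E_i)$ and the $x_l$. Then*
$$\operatorname{trdeg}_k k(j_1,\dots,j_n,x_1,\dots,x_m)+\lambda\ \ge\ n+m+\operatorname{rk}(j_1,\dots,j_n,x_1,\dots,x_m).$$

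Write $J(q)=q^{-1}+744+196884q+\cdots$, reduced modulo $p$.

**Corollary.** *Let $\operatorname{char}k=p>0$.*

1. *Let $\mathfrak m$ be the maximal ideal of $k[[t_1,\dots,t_d]]$. For each $i\le n$, suppose that either $0\ne q_i\in\mathfrak m$ and $j_i=J(q_i)$, or $1\neq q_i\in1+\mathfrak m$ and $j_i$ is the invariant of the deformation of an ordinary elliptic curve over $k$ with Serre–Tate parameter $q_i$. If the resulting curves are pairwise non-isogenous, then*
$$\operatorname{trdeg}_k k(q_1,j_1,\dots,q_n,j_n)\ \ge\ n+\operatorname{rk}(q_1,\dots,q_n).$$
2. *Let $K$ be a global function field and $v$ a place of $K$. The Tate periods of pairwise non-isogenous elliptic curves over $K$ with split multiplicative reduction at $v$ are algebraically independent over $K$.*
3. *If $q_1,\dots,q_n\in K_v^\times$ are algebraic over $K$, have positive valuation, and are pairwise multiplicatively independent, then $J(q_1),\dots,J(q_n)$ are algebraically independent over $K$.*

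The case $n=1$ of (2) and (3) is Voloch's theorem. The bound in (1) is attained when $d=1$ and the $q_i$ are polynomials. Adding derivatives cannot improve it (Remark 5.4), so $n$ is the correct replacement for $3n$.

We also prove an Ax–Schanuel theorem for connections, valid for every semisimple group in every characteristic (Theorem C, §3), and Kowalski's conjecture (Theorem D, §6). No novelty is claimed for the characteristic $0$ cases of these results.

The strategy of showing that a transverse image is a subgroup goes back to Ax [A] and is used in [BCFN, BNS, K1]. Section 2 carries it out without Lie algebras, differential forms or analysis. The monodromy argument in §4 follows the outline of [BNS]. The use of the Galois action on $Q(E)$ in §5 is Voloch's idea [V].

## 2. Cocycles and formal subgroups

Let $F/k$ be a field with a finite separating transcendence basis $\xi=(\xi_1,\dots,\xi_N)$. We allow $F/k(\xi)$ to be infinite.

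Let $R$ be a complete Noetherian local $k$-algebra. Call two $k$-homomorphisms $\varphi,\psi:F\to R$ *close* if they agree modulo $\mathfrak m_R$. We write $\iota$ for any evident inclusion. Let
$$\tau:F\to F[[\varepsilon]]=F[[\varepsilon_1,\dots,\varepsilon_N]]$$
be the unique $k$-homomorphism close to $\iota$ with $\tau\xi=\xi+\varepsilon$.

The pair $(\iota,\tau)$ is universal. Given a close pair $(\varphi,\psi)$, let $u:F[[\varepsilon]]\to R$ be the local homomorphism with $u\iota=\varphi$ and $u(\varepsilon)=\psi\xi-\varphi\xi$. Then $u\tau=\psi$, by uniqueness in Hensel's lemma.

Let $\mathcal G$ be a smooth formal group over $k$, not necessarily commutative, with coordinates $y=(y_1,\dots,y_r)$. Thus $\mathcal G(R)=\mathfrak m_R^{\oplus r}$ as a set. By a *formal subgroup* we mean a closed formal subgroup defined by a prime ideal of $k[[y]]$. Since $k$ is perfect, such a subgroup is smooth.

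A *cocycle on $F$ with values in $\mathcal G$* assigns to each close pair an element $c(\varphi,\psi)\in\mathcal G(R)$, compatibly with local homomorphisms $R\to R'$, such that
$$c(\varphi,\psi)\,c(\psi,\chi)=c(\varphi,\chi).$$

**Theorem 2.1.** *Suppose that $F$ is contained in an HS field $L$. Let $c$ be a cocycle on $F$ with $c(\iota,\theta)=1$ in $\mathcal G(L[[s]])$. Then $c$ takes values in a formal subgroup $\mathcal H\subset\mathcal G$, defined over $k$, with*
$$\dim\mathcal H\le\operatorname{trdeg}_kF-\operatorname{rk}F.$$

*Proof.* Write $c(\varepsilon)=(c_1,\dots,c_r)$ for the coordinates of $c(\iota,\tau)$. They lie in the maximal ideal of $F[[\varepsilon]]$. Put
$$\mathfrak a=\{f\in F[[y]]:f(c(\varepsilon))=0\}.$$
This is a prime ideal. Let $f^\varphi$ denote the result of applying $\varphi$ to the coefficients of $f$. By universality,
$$f^\varphi(c(\varphi,\psi))=0\quad\text{for all }f\in\mathfrak a\text{ and all close pairs }(\varphi,\psi).\tag{1}$$

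**Step 1: linear algebra.** Order $\mathbb N^r$ by total degree, and then lexicographically. Write $c(\varepsilon)^\alpha=\sum_\gamma w_\gamma(\alpha)\varepsilon^\gamma$ for the monomials in $c_1,\dots,c_r$. Each function $w_\gamma:\mathbb N^r\to F$ has finite support, since it vanishes for $|\alpha|>|\gamma|$. Let $W$ be the $F$-span of the $w_\gamma$.

For any $F$-algebra $B$, a series $f=\sum f_\alpha y^\alpha\in B[[y]]$ satisfies $f(c(\varepsilon))=0$ in $B[[\varepsilon]]$ exactly when $\sum_\alpha w(\alpha)f_\alpha=0$ for all $w\in W$.

Let $\Pi=\{\max\operatorname{supp}w:0\ne w\in W\}$. With a reduced echelon basis of $W$, the conditions become
$$f_\alpha=\sum_{\beta\notin\Pi,\ \beta<\alpha}m_{\alpha\beta}f_\beta\qquad(\alpha\in\Pi),$$
where the $m_{\alpha\beta}\in F$ do not depend on $B$. We conclude:

* **(a)** For any $F$-algebra $B$, if $f\in B[[y]]$ is supported on $\Pi$ and $f(c(\varepsilon))=0$, then $f=0$.
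* **(b)** For $\beta\notin\Pi$, the series $h_\beta=y^\beta+\sum_{\alpha\in\Pi,\,\alpha>\beta}m_{\alpha\beta}y^\alpha$ lies in $\mathfrak a$. Every $f\in\mathfrak a$ equals the convergent sum $\sum_{\beta\notin\Pi}f_\beta h_\beta$.

**Step 2: $\mathfrak a$ is defined over $k$.** The maps $\iota,\theta,\tau:F\to L[[s,\varepsilon]]$ are close, and
$$c(\iota,\tau)=c(\iota,\theta)\,c(\theta,\tau)=c(\theta,\tau).$$
So (1), applied to $(\theta,\tau)$, gives $h_\beta^\theta(c(\varepsilon))=0$. The difference $h_\beta^\theta-h_\beta$ is supported on $\Pi$, so it is zero by (a) with $B=L[[s]]$. Hence $h_\beta\in k[[y]]$.

Put $\mathfrak h=\mathfrak a\cap k[[y]]$ and $\mathcal H=\operatorname{Spf}k[[y]]/\mathfrak h$. Ideals of $F[[y]]$ are closed, so (b) gives $\mathfrak a=\mathfrak hF[[y]]$. The rings $k[[y]]/\mathfrak h$ and $F[[y]]/\mathfrak a$ therefore have the same Hilbert–Samuel function, and
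$$\dim\mathcal H=\dim F[[y]]/\mathfrak a.$$
By (1), $c$ takes values in $\mathcal H$.

**Step 3: $\mathcal H$ is a subgroup.** Let $\eta$ be a second set of $N$ variables. Consider the three maps $F\to F[[\varepsilon,\eta]]$ close to $\iota$ that send $\xi$ to $\xi$, $\xi+\varepsilon$ and $\xi+\varepsilon+\eta$. Their cocycle identity is
$$c(\varepsilon+\eta)=c(\varepsilon)\cdot c^\tau(\eta).\tag{2}$$
Here the dot is the group law, and $c^\tau$ is obtained by applying $\tau$ to the coefficients of $c$.

Let $f\in\mathfrak h$. Using the $h_\beta$, reduce $f(y\cdot y')$ modulo the ideal generated by $\mathfrak h(y)$ and $\mathfrak h(y')$ to a series $f_0\in k[[y,y']]$ supported on $\Pi\times\Pi$. All three points in (2) lie in $\mathcal H$, so
$$f_0(c(\varepsilon),c^\tau(\eta))=0.$$
Apply (a) with $B=F[[\varepsilon]]$, regarded as an $F$-algebra through $\tau$. This gives $f_0(c(\varepsilon),y')=0$. Applying (a) to each coefficient with respect to $y'$ then gives $f_0=0$. So $\mathcal H$ is closed under multiplication.

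Also $f(c(\varepsilon)^{-1})=f(c(\tau,\iota))=0$, so $f(y^{-1})\in\mathfrak h$. Thus $\mathcal H$ is closed under inversion.

**Step 4: $\dim\mathcal H\le N-e$, where $e=\dim F[[\varepsilon]]/(c_1,\dots,c_r)$.** The usual theorem on fibre dimensions does not bound the image of a formal map, so we use (2) again.

Applying $\tau$ to coefficients, while fixing $\varepsilon$ and $\eta$, defines a ring endomorphism of $F[[\varepsilon,\eta]]$. It induces the identity on the associated graded ring, so it is an automorphism. It sends $c_i(\eta)$ to $c_i^\tau(\eta)$. Hence the quotient by the $c_i^\tau(\eta)$ has dimension $N+e$.

Put $\varepsilon'=\varepsilon+\eta$. By (2), in any quotient ring we have $c^\tau(\eta)=1$ exactly when $c(\varepsilon')=c(\varepsilon)$. Therefore
$$\dim F[[\varepsilon,\varepsilon']]/\big(c_i(\varepsilon')-c_i(\varepsilon):i\le r\big)=N+e.$$

Since $F$ is infinite, there are linear forms $\ell_1,\dots,\ell_e$ forming a system of parameters of $F[[\varepsilon]]/(c_1,\dots,c_r)$. Set
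$$C=F[[\varepsilon,\varepsilon']]/\big(c_i(\varepsilon')-c_i(\varepsilon)\ (i\le r),\ \ \ell_1(\varepsilon'),\dots,\ell_e(\varepsilon')\big).$$
Then $\dim C\ge N$. The ring $C/(\varepsilon)$ has finite length, so $C$ is finite over $F[[\varepsilon]]$. As $F[[\varepsilon]]$ is a domain of dimension $N$, the map $F[[\varepsilon]]\to C$ is injective.

Let $\mathfrak b$ be the kernel of
$$F[[y]]\to F[[\varepsilon']]/(\ell_1,\dots,\ell_e),\qquad y\mapsto c(\varepsilon').$$
This map is finite, so $\dim F[[y]]/\mathfrak b=N-e$. For $f\in\mathfrak b$ we have $f(c(\varepsilon))=f(c(\varepsilon'))=0$ in $C$. By injectivity, $f\in\mathfrak a$. So $\mathfrak b\subset\mathfrak a$, which proves the claim.

**Step 5: $e\ge\operatorname{rk}F$.** The local map $u:F[[\varepsilon]]\to L[[s]]$ attached to $(\iota,\theta)$ kills each $c_i$. The image of the maximal ideal generates $I=(\theta\xi_i-\xi_i:i\le N)$. This ideal contains $\theta a-a=u(\tau a-a)$ for every $a\in F$, so its height is $\operatorname{rk}F$. The dimension inequality for the local homomorphism $F[[\varepsilon]]/(c_1,\dots,c_r)\to L[[s]]$ gives
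$$d\le e+\dim L[[s]]/I=e+d-\operatorname{rk}F.\qquad\blacksquare$$

## 3. Connections

For a smooth algebraic group $G/k$, let $\widehat G$ be its completion at the identity, so that $\widehat G(R)=\ker(G(R)\to G(R/\mathfrak m_R))$. We use the following published result, valid in every characteristic.

**Proposition 3.1** ([K1, Proposition 1.5]). *For every formal subgroup $\mathcal H\subset\widehat G$ there is an algebraic subgroup $M\subset G$ with $\widehat{[M,M]}\subset\mathcal H\subset\widehat M$.*

In particular, a Zariski dense formal subgroup of a connected group $G$ contains $\widehat{[G,G]}$.

Let $G$ be smooth, connected and affine. Let $K/k$ be finitely generated, with separating transcendence basis $\xi_1,\dots,\xi_m$. A *connection* is a cocycle $a$ on $K$ with values in $\widehat G$. In characteristic $0$, these are the parallel transports of flat rational connections on the trivial $G$-bundle.

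Write $a(\varepsilon)=a(\iota,\tau)\in G(K[[\varepsilon]])$. We say that $a$ is *dense* if no nonzero $P\in K[\varepsilon]\otimes_kk[G]$ satisfies $P(\varepsilon,a(\varepsilon))=0$. This says that the leaf through the generic point is Zariski dense.

**Theorem C.** *Let $a$ be a dense connection, let $K$ be contained in an HS field $L$, and let $g\in G(L)$ satisfy $\theta g=g\cdot a(\iota,\theta)$. Then there is a Zariski dense formal subgroup $\mathcal H\subset\widehat G$ with*
$$\operatorname{trdeg}_kK(g)\ge\dim\mathcal H+\operatorname{rk}K(g).$$
*If $G=[G,G]$, for instance if $G$ is semisimple, then $\dim\mathcal H=\dim G$.*

*Proof.* On $F=K(g)$ define
$$c(\varphi,\psi)=\varphi(g)\,a(\varphi|_K,\psi|_K)\,\psi(g)^{-1}.$$
This is a cocycle with $c(\iota,\theta)=1$. Let $\mathcal H$ be given by Theorem 2.1. In view of Proposition 3.1, it suffices to show that $c(\iota,\tau_F)$ is a generic point of $G$. Here $\tau_F:F\to F[[\varepsilon'_1,\dots,\varepsilon'_N]]$ is the universal map for $F$.

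Extend $\xi_1,\dots,\xi_m$ to a transcendence basis $\xi_1,\dots,\xi_N$ of $F$, not necessarily separating. Put $\delta_i=\tau_F\xi_i-\xi_i$. Modulo a prime ideal containing all the $\delta_i$, every element of $\tau_F(F)$ is algebraic over $F$. Hence so is each $\varepsilon'_i$. But a non-unit of a domain that is algebraic over a subfield is zero. So the $\delta_i$ form a system of parameters, and are therefore analytically independent over $F$.

We have $a(\iota,\tau_F)=a(\delta_1,\dots,\delta_m)$. This is a generic point of $G$ over $F(\delta_1,\dots,\delta_N)$. Indeed, expanding a nonzero relation in the monomials in $\delta_{m+1},\dots,\delta_N$ and in a basis of $F/K$ would contradict density.

The coordinates of $g$ and $\tau_F(g)$ are algebraic over $F(\delta_1,\dots,\delta_N)$. So $g\,a(\iota,\tau_F)\,\tau_F(g)^{-1}$ is also generic. $\blacksquare$

## 4. Proof of Theorem A

Let $\Gamma$ be $\mathrm{PSL}_2(\mathbb Z)$ or $\mathrm{PGL}_2(A)$. Let $Y\subset\mathbb A^1$ be the complement of the elliptic values of $j$, which are $\{0,1728\}$ or $\{0\}$ respectively. Over $Y$, the map $j$ is a local isomorphism and $\Gamma$ acts freely.

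Put $L=\operatorname{Frac}k[[t_1,\dots,t_d]]$, $j_i=j(z_i)$, $K=k(j_1,\dots,j_n)$ and $G=\mathrm{PGL}_2^n$.

### 4.1 The connection

For $z\in j^{-1}(Y)$, let $g(z)\in\mathrm{PGL}_2(k)$ be the Möbius transformation
$$\varepsilon\longmapsto z+\frac{j^{[1]}(z)\,\varepsilon}{j^{[1]}(z)^2+j^{[2]}(z)\,\varepsilon}.$$
In every characteristic, it is the unique Möbius transformation $\mu$ with $\mu(0)=z$ and $j(\mu(\varepsilon))\equiv j(z)+\varepsilon\pmod{\varepsilon^3}$. Hence
$$g(\gamma z)=\gamma\, g(z)\qquad(\gamma\in\Gamma).\tag{3}$$

Let $h(\varepsilon)$ be the series without constant term that solves $j(z+h)=j(z)+\varepsilon$. Consider $g(z)^{-1}g(z+h(\varepsilon))$, written as a matrix with lower right entry $1$. By (3), its coefficients are $\Gamma$-invariant functions of $z$. The translation by $z$ cancels, so they are polynomials in the $j^{[\nu]}$ and $1/j^{[1]}$.

Each $j^{[\nu]}$ is meromorphic at the cusp. This is clear over $\mathbb C$. In the Drinfeld case, $j$ is a Laurent series with finite principal part in $u=1/e_A(z)$, where $e_A$ is the additive exponential of the lattice $A$. The claim then follows from $u(z+h)=u/(1+u\,e_A(h))$.

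The coefficients are therefore rational functions of $j$, regular on $Y$. So
$$g(z)^{-1}g(z+h(\varepsilon))=a_0(j(z),\varepsilon),\qquad a_0\in\mathrm{PGL}_2\big(\mathcal O(Y)[[\varepsilon]]\big).\tag{4}$$
It follows from (4) that $a_0(w,0)=1$ and $a_0(w,\varepsilon)\,a_0(w+\varepsilon,\eta)=a_0(w,\varepsilon+\eta)$. Thus
$$a(\varphi,\psi)=\big(a_0(\varphi j_i,\ \psi j_i-\varphi j_i)\big)_{i\le n}$$
is a connection on $K$ with group $G$.

Since $z_i$ is nonconstant, $f\mapsto f(z_i)$ embeds the field of meromorphic functions on $\Omega$ in $L$. By (4), the point $\mathbf g=(g(z_i))_i\in G(L)$ satisfies $\theta\mathbf g=\mathbf g\cdot a(\iota,\theta)$. The field $K(\mathbf g)$ contains the $z_i$ and is contained in the field of Theorem A. By Theorem C, it remains only to prove that $a$ is dense.

### 4.2 Monodromy

Let $X\subset Y^n$ be a smooth dense open subset of the locus of $(j_1,\dots,j_n)$ over $k$. Let $\widetilde X$ be a connected component of its preimage in $\Omega^n$, and let $\Delta\subset\Gamma^n$ be the stabilizer of $\widetilde X$.

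**Lemma 4.1.** *$\Delta$ is Zariski dense in $G$.*

*Proof.* By hypothesis, $X$ lies in no proper weakly special subvariety. Over $\mathbb C$ the lemma is then the André–Deligne monodromy theorem, as used in [PT, §6]. We treat the Drinfeld case.

Let $E_i/K$ be a Drinfeld module of rank $2$ with invariant $j_i$. Put $O=\mathbb F[[T]]$ and $\Lambda=\mathbb F((T))$. Let $\rho_i:\operatorname{Gal}(K^{\rm sep}/K)\to\mathrm{GL}_2(O)$ be the representation on the $T$-adic Tate module. We use three standard facts.

* **(i)** In suitable bases, the image of $(\rho_i)_i$ in $\mathrm{PGL}_2(O)^n$ is the closure of $\Delta$ (compare [BP]). Indeed, let $\Gamma_\nu=\ker(\Gamma\to\mathrm{PGL}_2(A/T^\nu))$. Then $\Gamma_\nu\backslash j^{-1}(Y)$ is a component of the finite étale cover of $Y$ that classifies bases of the $T^\nu$-torsion up to scalars. The image of $\widetilde X$ is a connected component of the induced cover of $X$, and its stabilizer is $\Delta$ modulo $T^\nu$. Algebraic and analytic connected components coincide.
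* **(ii)** The character $\det\rho_i$ is the Tate character of a Drinfeld module of rank one [vdH]. That module becomes isomorphic to the Carlitz module over a finite separable extension.
* **(iii)** Over a finitely generated field, Drinfeld modules of generic characteristic with isomorphic rational Tate modules are isogenous. This follows from the Tate conjecture proved by Taguchi and Tamagawa; see [Ta, P].

We may replace $K$ by finite separable extensions. The torsion of the Carlitz module is defined over $k$, so by (ii) we may assume that $\det\rho_i=1$.

Apply (i) to $Y$ itself, whose monodromy group is $\Gamma$. The group $\mathrm{SL}_2(A)$ is dense in $\mathrm{SL}_2(O)$, and the absolute Galois group of $K$ has open image in that of $k(j_i)$. Hence each $\rho_i$ has open image in $\mathrm{SL}_2(O)$.

Suppose that $\Delta$ is not dense. Since $\Delta$ consists of $\mathbb F(T)$-points, (i) shows that the Zariski closure $M$ of the Galois image in $\mathrm{PGL}_2(\overline\Lambda)^n$ is proper. It surjects onto each factor, and $\mathrm{PGL}_2(\overline\Lambda)$ is a nonabelian simple group, also for $p=2$. By Goursat's lemma, the projection of $M$ to some pair of factors, say the first two, is the graph of an automorphism.

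By the Schreier–van der Waerden theorem, this automorphism is an inner automorphism composed with a field automorphism. Its graph is Zariski closed, so the field automorphism is $x\mapsto x^{p^b}$ for some $b\in\mathbb Z$. Exchanging the two factors if necessary, assume $b\ge0$. Comparing the invariant $\operatorname{tr}^2/\det$ gives
$$\operatorname{tr}\rho_2(\sigma)=\pm(\operatorname{tr}\rho_1(\sigma))^{p^b}\quad\text{for all }\sigma.$$
The image of $\rho_2$ contains $\begin{pmatrix}1+vw&v\\w&1\end{pmatrix}$ for all sufficiently small $v,w\in O$. The trace $2+vw$ is not always a $p$-th power in $\Lambda$. Hence $b=0$.

For odd $p$ the sign is $+$ on an open subgroup, and for $p=2$ there is no sign. So, after a finite extension, $\rho_1$ and $\rho_2$ have equal traces. They are absolutely irreducible, hence isomorphic over $\Lambda$.

Now write $K=k(X_0)$, where $X_0$ is a geometrically integral variety over a finitely generated field $k_0\subset k$. We may assume that $E_1$, $E_2$ and the isomorphisms in (ii) are defined over $K_0=k_0(X_0)$. Let $V_1,V_2$ be the rational Tate modules over $K_0$. They have equal determinants.

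The absolute Galois group of $K$ maps onto the normal subgroup $\mathcal N=\operatorname{Gal}(K_0^{\rm sep}/K_0k_0^{\rm sep})$. The space $\operatorname{Hom}_{\mathcal N}(V_1,V_2)$ is a line, so $V_2\cong V_1\otimes\chi$ for a character $\chi$. Taking determinants gives $\chi^2=1$. Thus $V_1\cong V_2$ over an extension of $K_0$ of degree at most $2$. By (iii), $E_1$ and $E_2$ are isogenous, a contradiction. $\blacksquare$

### 4.3 Density

Suppose that $P(\varepsilon,a(\varepsilon))=0$ with $0\ne P\in K[\varepsilon]\otimes k[G]$. Shrink $X$ so that it is affine, the coefficients of $P$ are regular, and the separating transcendence basis $\xi$ defines an étale map $X\to\mathbb A^m$. Then $a(\varepsilon)$ has coefficients in $\mathcal O(X)$.

Choose $o\in X(k)$ at which the specialization $P_o$ is nonzero, and a point $z^0\in\Omega^n$ above $o$. Let $\widetilde X$ be the component through $z^0$. We apply $j$ and $g$ to tuples coordinatewise. By (4), the analytic function
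$$z\longmapsto P_o\big(\xi(j(z))-\xi(o),\ g(z^0)^{-1}g(z)\big)$$
on $\widetilde X$ has zero Taylor series at $z^0$. Since $\widetilde X$ is smooth and connected, the function vanishes identically.

Replace $z$ by $\gamma z$ with $\gamma\in\Delta$. By (3) and Lemma 4.1, the function $P_o(\xi(j(z))-\xi(o),\,\cdot\,)$ vanishes on $G$ for every $z\in\widetilde X$. The values $\xi(j(z))$ fill a neighbourhood of $\xi(o)$, so $P_o=0$. This contradiction shows that $a$ is dense, and proves Theorem A. $\blacksquare$

## 5. Proof of Theorem B

In this section $\operatorname{char}k=p>0$.

### 5.1 Kummer classes

Let $F$ be as in §2, and let $\alpha\in\widehat{F^\times}$ be represented by $(a_\nu)$. For a close pair put
$$c_\alpha(\varphi,\psi)=\lim_{\nu\to\infty}\psi(a_\nu)/\varphi(a_\nu)\ \in\ 1+\mathfrak m_R.$$
Changing $a_\nu$ by a $p^\nu$-th power changes the quotient by an element of $(1+\mathfrak m_R)^{p^\nu}$. So the limit exists and is well defined. It is a cocycle with values in $\widehat{\mathbb G}_m$, and it is $\mathbb Z_p$-linear in $\alpha$.

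**Lemma 5.1.** *If $c_\alpha(\iota,\tau)=1$, then $\alpha=1$. In particular, $\widehat{F^\times}$ is torsion-free.*

*Proof.* Fix $\nu$. We have $\tau a_\nu\equiv a_\nu$ modulo $(\varepsilon_1^{p^\nu},\dots,\varepsilon_N^{p^\nu})$. Since $F=F^{p^\nu}(\xi)$, we can write $a_\nu=\sum b_\gamma^{p^\nu}\xi^\gamma$ with $0\le\gamma_i<p^\nu$. Modulo the same ideal,
$$\tau a_\nu\equiv\sum b_\gamma^{p^\nu}(\xi+\varepsilon)^\gamma.$$
Take $\gamma$ of maximal total degree with $b_\gamma\neq0$. The coefficient of $\varepsilon^\gamma$ is $b_\gamma^{p^\nu}$, so $\gamma=0$. Thus $a_\nu$ is a $p^\nu$-th power.

The last assertion follows because $1+(\varepsilon)F[[\varepsilon]]$ has no $p$-torsion. $\blacksquare$

The next statement is a field-theoretic form of Kowalski's theorem for tori [K1].

**Proposition 5.2.** *Let $F$ be contained in an HS field $L$. If $\alpha_1,\dots,\alpha_r\in\widehat{F^\times}$ are $\mathbb Z_p$-independent and become trivial in $\widehat{L^\times}$, then $\operatorname{trdeg}_kF\ge r+\operatorname{rk}F$.*

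*Proof.* The cocycle $c=(c_{\alpha_1},\dots,c_{\alpha_r})$ satisfies $c(\iota,\theta)=1$. Let $\mathcal H\subset\widehat{\mathbb G}_m^r$ be given by Theorem 2.1. It suffices to show that $\mathcal H$ is the whole group.

Let $D_\nu\subset\mathbb Z_p^r$ be the group of characters that are trivial on $\mathcal H\cap\mu_{p^\nu}^r$. Closed subgroup schemes of a diagonalizable group are cut out by characters, so
$$D_\nu=D_{\nu+1}+p^\nu\mathbb Z_p^r.$$
If $\mathcal H$ is proper, then some $D_\nu$ contains an element outside $p^\nu\mathbb Z_p^r$. Successive corrections of this element converge to a nonzero $b\in\bigcap_\nu D_\nu$. The character $b$ is then trivial on $\mathcal H$. By Lemma 5.1, $\prod\alpha_i^{b_i}=1$, a contradiction. $\blacksquare$

### 5.2 Independence of the classes $Q(E)$

We recall the construction of $Q(E)$ for an ordinary elliptic curve over a separably closed field $F$. Choose a generator $P=(P_\nu)$ of $\varprojlim E[p^\nu]^{\text{ét}}(F)\cong\mathbb Z_p$. The Weil pairing with $P_\nu$ identifies the connected part of $E[p^\nu]$ with $\mu_{p^\nu}$. The fibre of $E[p^\nu]$ above $P_\nu$ is then a $\mu_{p^\nu}$-torsor, and so has a class in $F^\times/(F^\times)^{p^\nu}$. These classes form $Q(E,P)\in\widehat{F^\times}$.

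The construction commutes with homomorphisms of separably closed fields. It uses $P$ twice, so
$$Q(E,uP)=Q(E,P)^{u^2}\qquad(u\in\mathbb Z_p^\times).\tag{5}$$
For a Tate curve with parameter $q$, and for a deformation with Serre–Tate parameter $q$, the class $Q(E)$ equals $q$ up to a unit exponent [KM, §§8.8–8.9].

**Proposition 5.3.** *In the situation of Theorem B, put $F_0=k(j_1,\dots,j_n,x_1,\dots,x_m)$. Let $F$ be its separable closure in $L$, and choose models of the $E_i$ over $F_0$. Then*
$$Q(E_1),\dots,Q(E_n),\ x_1,\dots,x_m$$
*are $\mathbb Z_p$-independent in $\widehat{F^\times}$.*

The models exist because the $j$-invariant determines an elliptic curve over a separably closed field.

*Proof.* We use twice that an element which becomes a $p^\nu$-th power in a separable extension is already a $p^\nu$-th power.

*The $x_l$ are independent.* A relation $\prod x_l^{b_l}=1$ in $\widehat{F^\times}$ already holds in $\widehat{F_0^\times}$. It gives $\sum b_l\operatorname{div}(x_l)=0$ on a normal projective model of $F_0$. These divisors are $\mathbb Z$-independent by hypothesis, hence $\mathbb Z_p$-independent.

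*Each $Q(E_i)$ is nontrivial.* Choose a discrete valuation $v$ of $F_0$ with $v(j_i)<0$, and let $F_v$ be the completion. Over $F_v^{\rm sep}$, the curve $E_i$ is a Tate curve with parameter $q\in F_v^\times$, where $v(q)>0$. If $Q(E_i)=1$, then $q$ is a $p^\nu$-th power in $F_v$ for every $\nu$. This is impossible.

*The Galois action.* Write $F_0=k(X_0)$, where $X_0$ is geometrically integral over a finitely generated field $k_0\subset k$. We may assume that the $E_i$ and $x_l$ are defined over $K_0=k_0(X_0)$. Let
$$\chi_i:\operatorname{Gal}(K_0^{\rm sep}/K_0)\to\mathbb Z_p^\times$$
be the character of the étale quotient of $E_i[p^\infty]$.

Every $\sigma\in\operatorname{Gal}(K_0^{\rm sep}/K_0)$ extends to an automorphism of $F$. To see this, first extend $\sigma|_{k_0^{\rm sep}}$ to $k$. The fields $k$ and $K_0^{\rm sep}$ are linearly disjoint over $k_0^{\rm sep}$, so we obtain an automorphism of their compositum. It extends to the separable closure $F$ of that compositum.

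The group $\operatorname{Aut}(F/K_0)$ acts linearly on the $\mathbb Q_p$-vector space $\widehat{F^\times}\otimes_{\mathbb Z_p}\mathbb Q_p$. It fixes the $x_l$. By (5) and Lemma 5.1, $Q(E_i)$ is a nonzero eigenvector with character $\chi_i^2$. It therefore suffices to show that $1,\chi_1^2,\dots,\chi_n^2$ are distinct.

*The characters are distinct.* Spread out the $E_i$ to ordinary elliptic curves over a normal $\mathbb F_p$-variety with function field $K_0$. At a closed point with residue field of size $w$, the value of $\chi_i$ on Frobenius is the $p$-adic unit root $\pi_i$ of the Frobenius polynomial. Its complex absolute value is $\sqrt w$, so $\chi_i^2\ne1$.

Suppose that $\chi_i^2=\chi_l^2$ with $i\neq l$. After an étale cover of degree at most $2$, we have $\chi_i=\chi_l$. Then the Frobenius traces $\pi_i+w/\pi_i$ and $\pi_l+w/\pi_l$ agree at all closed points. By Chebotarev's theorem, the rational $\ell$-adic Tate modules, for a prime $\ell\neq p$, have isomorphic semisimplifications.

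For abelian varieties over finitely generated fields of characteristic $p$, these modules are semisimple and determine the isogeny class. This is the theorem of Zarhin and Mori; see [Z], which includes $p=2$. So $E_i$ and $E_l$ are isogenous, a contradiction. $\blacksquare$

### 5.3 Conclusion

*Proof of Theorem B.* By Proposition 5.3, the $Q(E_i)$ and the $x_l$ generate a free submodule of rank $n+m$ in $\widehat{F^\times}$. The kernel of its map to $\widehat{L^\times}$ has rank $n+m-\lambda$. Proposition 5.2 gives
$$\operatorname{trdeg}_kF_0=\operatorname{trdeg}_kF\ \ge\ n+m-\lambda+\operatorname{rk}F.$$
Since $\operatorname{rk}F\ge\operatorname{rk}F_0$, the theorem follows. $\blacksquare$

*Proof of the Corollary.* For (1), let $L$ be the separable closure of $\operatorname{Frac}k[[t_1,\dots,t_d]]$. Each $j_i$ is a nonconstant Laurent series evaluated at a nonzero element of $\mathfrak m$, so $j_i\notin k$.

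Choose monomials $x_1,\dots,x_m$ in the $q_i$ that form a basis of the group generated by the $q_i$ in the torsion-free group $L^\times/k^\times$. Then $k(x_1,\dots,x_m)=k(q_1,\dots,q_n)$. Constants are trivial in $\widehat{L^\times}$, so each $Q(E_i)$ lies in the span of the $x_l$. Hence $\lambda\le m$, and Theorem B gives (1).

For (2) and (3), embed $K_v$ in $k((t))$ with $k=\overline{\mathbb F}_p$. In (3), the Tate curves are pairwise non-isogenous, because isogenous Tate curves have multiplicatively dependent parameters. In both cases (1) gives
$$\operatorname{trdeg}_kk\big(q_i,J(q_i):i\le n\big)\ge n+1.$$
One of the two $n$-tuples is algebraic over $kK$, which has transcendence degree $1$ over $k$. So the other is algebraically independent over $kK$. $\blacksquare$

**Remark 5.4 (derivatives add nothing).** Take $F=k(J)^{\rm sep}\subset k((q))^{\rm sep}$, with $\xi=J$ and $\theta q=q+s$. Let $Q\in\widehat{F^\times}$ be the class of the Tate curve, normalized so that it maps to $q$. Put $c(\varepsilon)=c_Q(\iota,\tau)\in F[[\varepsilon]]$. By universality,
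$$c\big(J(q+s)-J(q)\big)=1+s/q.$$
So $c$ has nonzero linear term, and inverting the series gives $J(q+s)\in F[[s/q]]$. Every $q^\nu J^{[\nu]}(q)$ is therefore algebraic over $k(J)$. The same argument applies to Serre–Tate parameters.

## 6. Ax's intersection theorem in every characteristic

The following is Kowalski's conjecture, over an algebraically closed field and for an irreducible formal subvariety.

**Theorem D.** *Let $G$ be a smooth algebraic group over $k$, and let $\mathcal A\subset\widehat G$ be a formal subgroup. Let $\mathcal K\subset\mathcal A$ be an integral closed formal subscheme, with Zariski closure $V\subset G$. Then there is a formal subgroup $\mathcal B\subset\widehat G$ that contains $\mathcal A$ and the completion $\widehat V$ at the identity, with*
$$\dim\mathcal B\le\dim V+\dim\mathcal A-\dim\mathcal K.$$

*Proof.* Replace $G$ by the Zariski closure of $\mathcal A$. By Proposition 3.1, $\mathcal A$ is then normal. Let $\pi:\widehat G\to\mathcal G=\widehat G/\mathcal A$ be the quotient. It is a smooth homomorphism of relative dimension $\dim\mathcal A$.

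Let $F=k(V)$, and let $v\in G(F)$ be the generic point of $V$. Then
$$c(\varphi,\psi)=\pi\big(\varphi(v)^{-1}\psi(v)\big)$$
is a cocycle on $F$.

Let $\mathcal U=\operatorname{Spf}S$ be any integral closed formal subscheme of $\widehat V$ that is Zariski dense in $V$. Put $L=\operatorname{Frac}S\supset F$. By the Cohen–Gabber theorem [KS], $S$ is finite and generically separable over a subring $k[[t_1,\dots,t_d]]$, where $d=\dim\mathcal U$. So $t\mapsto t+s$ makes $L$ an HS field.

The ring
$$S\widehat\otimes_kS=S\otimes_{k[[t]]}k[[t,t']]\otimes_{k[[t']]}S$$
maps to $L[[s]]$, by $\iota$ on the first factor, $t'\mapsto t+s$ on the second, and $\theta$ on the third. This map is injective. Indeed, it is injective on $k[[t,t']]$, and $S\widehat\otimes_kS$ is a domain finite over that ring. Here we use Chevalley's theorem that a completed tensor product of complete local domains with algebraically closed coefficient field $k$ is a domain.

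Let $v_1,v_2\in\widehat G(S\widehat\otimes_kS)$ be the two tautological points. The map above sends $v_1^{-1}v_2$ to $v^{-1}\theta(v)$. It does so also as points of $\widehat G$, since a local homomorphism $\widehat{\mathcal O}_{G,1}\to L[[s]]$ is determined by its restriction to $\mathcal O_{G,1}$. Hence, for every formal subgroup $\mathcal B$,
$$v^{-1}\theta(v)\in\mathcal B(L[[s]])\iff v_1^{-1}v_2\in\mathcal B(S\widehat\otimes_kS)\iff\mathcal U\subset\mathcal B.\tag{6}$$
For the forward direction of the last equivalence, specialize $v_1$ to the identity.

The local coordinates $y_i$ of $G$ generate $\mathfrak m_S$. So each $t'_l-t_l$ lies in the ideal generated by the elements $1\otimes y_i-y_i\otimes1$. Mapping to $L[[s]]$ shows that $\operatorname{rk}F=d$.

First take $\mathcal U=\mathcal K$. By (6) applied to $\mathcal A$, we have $c(\iota,\theta)=1$. By Theorem 2.1, $c$ takes values in a formal subgroup $\mathcal H$ with $\dim\mathcal H\le\dim V-\dim\mathcal K$. Put $\mathcal B=\pi^{-1}(\mathcal H)$. It contains $\mathcal A$ and satisfies the dimension bound.

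Now let $\mathcal U$ be any irreducible component of $\widehat V$. It is Zariski dense in $V$, because completion is flat. All values of $c$ lie in $\mathcal H$, so (6) gives $\mathcal U\subset\mathcal B$. Since $\widehat V$ is reduced, $\widehat V\subset\mathcal B$. $\blacksquare$
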